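\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bE}{\breve{E}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
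\newcommand{\tU}{\widetilde{U}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}

\title{Hodge filtrations in the completed cohomology of quaternionic Shimura curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Shimura curve over a totally real field whose quaternion algebra ramifies at a $p$-adic place with completion $L$. We describe all locally $\Qp$-analytic vectors in the eigenspace of its completed cohomology attached to a Hilbert modular form of regular weight. The description uses the Lubin--Tate tower, the partially algebraic vectors on a definite quaternion algebra, and one Hodge line. Over $\mathbb{Q}$ it is a theorem of Li, Su and Wu. We then compute the morphisms between these representations of $D_L^\times$ and prove that they determine the local Galois representation, except for principal series over $\Qp$. So the loss of the Hodge filtration found by Li, Su and Wu occurs for no other field. For $L\ne\Qp$ we assume that an adjoint Selmer group vanishes, which is known for all forms without complex multiplication.
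\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite extension $L$ of $\Qp$, and a large finite extension $E$ of $\Qp$ as coefficient field. Put $\Sigma=\Hom(L,E)$, $G=\GL_2(L)$ and $\check G=D_L^\times$, where $D_L$ is the quaternion division algebra over $L$. The representations of $\check G$ in the $p$-adic Langlands program have been studied mainly for $L=\Qp$; see \cite{Sch18,Pas,DPS,HW,LW,Xia1}.

For Shimura curves over $\mathbb{Q}$, Li, Su and Wu \cite[Theorem 1.1]{LSW} computed the locally analytic vectors attached to a regular de Rham Galois representation. They are a quotient of a coherent cohomology group of the Lubin--Tate tower, and in the crystalline case they forget the Hodge filtration. Two questions remain. For $L\neq\Qp$, \cite[Remark 1.2]{LSW} indicates an extension only to the small subspace of locally $L$-analytic vectors. And in the supercuspidal and Steinberg cases it is expected, but not proved, that the Hodge filtration can be recovered \cite[Remark 1.7, \S3.3]{LSW}. This paper treats both.

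Let $F$ be a totally real field and $v\mid p$ a place with $F_v=L$. Let $D$ be a quaternion algebra over $F$ that is ramified at $v$ and split at exactly one infinite place. Exchanging the invariants at these two places gives a definite algebra $\bar D$. Fix a level $K^v$ and an infinite-dimensional algebraic automorphic representation $\pi$ of $\bar D^\times$ with $\pi^{K^v}\ne0$. Write its weight at $v$ as $\bigotimes_{\sigma\in\Sigma}V_\sigma$, with $V_\sigma=\mathrm{Sym}^{k_\sigma}\otimes\det^{r_\sigma}$. Let $\rho$ be its Galois representation, $\rho_v$ the restriction to $\Gal_L$, and $\fp$ the corresponding ideal of the Hecke algebra.

Let $\cA$ be the space of $p$-adic automorphic forms on $\bar D^\times$, and $\tH^1$ the completed cohomology of the Shimura curve of $D$. Both are completed at $v$. Both have level $K^v$, the central character of $\pi$, and the weight of $\pi$ at the other places above $p$. Put
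\[
\check\Pi(\rho)=\Hom_{\Gal_F}(\rho,\tH^1[\fp]),\qquad \tau=\check\Pi(\rho)^{\la},\qquad \Pi=\cA[\fp]^{\la},
\]
where $\la$ means locally $\Qp$-analytic. For a locally analytic representation $M$ of $G$ or $\check G$, let $M^\sigma$ be the sum of the copies of $V_\sigma$ under the $\sigma$-component of the Lie algebra.

Let $\cM$ be the Lubin--Tate space of height $2$ for $L$ at infinite level. We base change it along $\sigma$ to $\bE$, the completed maximal unramified extension of $E$. The Gross--Hopkins map $\pi_{\mathrm{GM}}:\cM\to\PP$ is a $G$-torsor over the Severi--Brauer curve of $D_L$. To a representation $\Xi=\Xi^\sigma$ of $G$ we attach
\[
\cV(\Xi)=\bigl(\pi_{\mathrm{GM},*}\hO(-k_\sigma-r_\sigma)\ho_E\Xi\bigr)^G,\qquad \widetilde\tau_\sigma(\Xi)=H^1(\PP,\cV(\Xi)).
\]
Let $\Fil_\sigma$ be the Hodge line in the plane $D_{\dR,\sigma}(\rho_v)$. We assume throughout:
\begin{equation}\tag{S}
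L=\Qp\quad\text{or}\quad H^1_f(F,\ad^0\rho)=0.
\end{equation}
By Newton and Thorne \cite{NT}, this Selmer group vanishes unless $\pi$ has complex multiplication by a subfield of $F(\zeta_{p^\infty})$. There is no condition on $p$, on the type of $\pi_v$, or on the reduction of $\rho$.

\begin{theorem}[Theorems \ref{thm:surj}, \ref{thm:hodge}, \ref{thm:hom}, \ref{thm:det}]\label{thm:main}
Let $\sigma\in\Sigma$. Let primes denote a second set of global data satisfying (S), with the same local field $L$.
\begin{enumerate}
\item[(1)] There are $\check G$-equivariant topological isomorphisms
\begin{align*}
\widetilde\tau_\sigma(\Pi^\sigma)^\sigma&\cong D_{\dR,\sigma}(\rho_v)\otimes\tau^\sigma\ho\bE,\\
\check\Pi(\rho)^{\la}\ho\bE&\cong\widetilde\tau_\sigma(\Pi^\sigma)\big/\bigl(\Fil_\sigma\otimes\,\tau^\sigma\ho\bE\bigr).
\end{align*}
\item[(2)] Suppose that $\pi$ and $\pi'$ have the same weight at $v$. Then $\widetilde\tau_\sigma$ identifies $\Hom_{\check G}(\tau,\tau')$ with the space of those $\phi\in\Hom_G(\Pi^\sigma,\Pi'^\sigma)$ for which $\widetilde\tau_\sigma(\phi)$ respects the Hodge lines.
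\item[(3)] Suppose that $\tau^{\oplus m}\cong\tau'^{\oplus m'}$ for some $m,m'\geq1$. If $L\neq\Qp$, or if $\pi_v$ is a discrete series representation, then $\rho_v\cong\rho'_v$.
\end{enumerate}
\end{theorem}

For $F=\mathbb{Q}$, the space $\Pi^\sigma$ is a multiple of $\pi_p\otimes V_\sigma$, and (1) is the description $\check\Pi(\rho)^\la\cong\tau(\rho_p)^{\oplus m}$ of \cite{LSW}. The other two parts give the expected complement.

\begin{corollary}\label{cor:Qp}
The representations $\tau(\rho_p)$ of \cite[Theorem 1.1]{LSW}, taken over $E$, satisfy $\End_{\check G}\tau(\rho_p)=E$. In the supercuspidal and Steinberg cases, $\tau(\rho_p)$ determines $\rho_p$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item[(i)] Part (3) is sharp. For principal series over $\Qp$, the representation $\tau(\rho_p)$ depends only on the Weil--Deligne representation and the weights \cite[\S3.3]{LSW}. For $L\ne\Qp$, a crystalline $\rho_v$ has in general $[L:\Qp]-1$ Hodge parameters, and $\tau$ sees all of them. It sees them although the locally $\sigma$-analytic vectors, for each single $\sigma$, are built from $\pi_v$ and the weights alone.
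\item[(ii)] For $L\neq\Qp$ we do not prove that $\tau$ depends only on $\rho_v$. The theorem turns this into a question about the smaller representation $\Pi^\sigma$; see Remark \ref{rem:local}. We also do not remove (S), and we do not treat representations that are not de Rham.
\item[(iii)] Qiu and Su \cite{QS} describe the vectors that are analytic at one embedding, for unitary Shimura curves. Jiang \cite{Jia1,Jia2} computes geometric Fontaine operators and proves classicality for Hilbert modular varieties. We start from a classical $\pi$ and claim nothing about classicality.
\end{enumerate}
\end{remark}

As in \cite{LSW}, the proof starts from Pan's factorization of the Fontaine operator \cite{Pan2}. When $L\neq\Qp$, the Hecke algebra no longer acts semisimply on $\sigma$-algebraic vectors, so one cannot simply pass to eigenspaces. Instead we restrict Pan's factorization to points of $\cM$. There it becomes a matrix factorization of the equation of the de Rham locus, with one factor from $G$ and one from $\check G$. Together with a vanishing criterion modelled on Casselman's theorem \cite{BB}, it shows that these equations form a regular sequence. The same factorization recovers $\Pi^\sigma$ from the highest weight vectors of $\tau$. Finally, Scholze's functor applied to $\Pi^\sigma$ gives the bundle of $\rho_v$ on the Fargues--Fontaine curve outside one point, and the Hodge line gives the lattice at that point.

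\subsection*{Overview}
In \S\ref{sec:geom} we set up the sheaves and prove the factorization. In \S\ref{sec:appl} we prove Theorem \ref{thm:main}. Appendix \ref{sec:app} contains the vanishing criterion.

\subsection*{Notation and conventions}
Our spaces are countable inductive limits of Banach spaces, and cohomology is formed in solid $E$-vector spaces. There $\ho$ with a Banach space is exact. By the open mapping theorem, exactness of a complex of such spaces can be tested on the underlying vector spaces. Unadorned tensor products are over $E$, and $\fib$ is the shifted cone.

For either group, $\fs_\sigma\cong\mathfrak{sl}_2=\langle e,h,f\rangle$ is the $\sigma$-component of the derived Lie algebra. For $J\subset\Sigma$ put $\fs_J=\prod_{j\in J}\fs_j$ and $V_J=\bigotimes_{j\in J}V_j$. Put $\Cas=h^2+2ef+2fe$ and $c_\sigma=\Cas-k_\sigma(k_\sigma+2)$. When $\sigma$ is fixed we omit it from $\fs,V,k,r,c$.

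Let $M(\lambda)$ be the Verma module of highest weight $\lambda$, and let $\mathfrak U=U(\fs)/c$. On complexes of $\mathfrak U$-modules define
\[
\bw_+=R\Hom_{\mathfrak U}(M(k),-),\qquad \bw_-=R\Hom_{\mathfrak U}(M(-k-2),-).
\]
Since $\mathfrak U/\mathfrak Ue=M(k)\oplus M(-k-2)$, we have
\begin{equation}\label{eq:n}
[M\xrightarrow{e}M]=\bw_+M\oplus\bw_-M .
\end{equation}
This is the decomposition by the eigenvalues of $h$ on $\ker e$ and of $h-2$ on $\operatorname{coker}e$. The inclusion $M(-k-2)\subset M(k)$ gives a map $\beta:\bw_+\to\bw_-$. It is $f^{k+1}$ on $H^0$, and its fibre is $R\Hom_{\mathfrak U}(V,-)$. If $c$ is surjective on an $\fs$-module $M$, then $R\Hom_{\mathfrak U}(-,M[c])=R\Hom_{\fs}(-,M)$. We write $\check\bw_\pm,\check\beta$ when the Lie algebra is that of $\check G$.

By the \emph{Poincar\'e lemma} we mean that a Lie algebra acting by independent vector fields on germs of analytic functions has no higher cohomology, with any finite-dimensional coefficients.

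\section{Locally analytic cohomology of the Shimura curve}\label{sec:geom}

\subsection{The Shimura curve and the Shimura set}

Let $\psi$ be the central character of $\cA$. For small congruence subgroups $K^1\subset\mathrm{SL}_2(\cO_L)$ and $Z_0\subset\cO_L^\times$,
\begin{equation}\label{eq:cofree}
\cA|_{K^1\times Z_0}\ \text{ is a finite sum of copies of }\ \cC(K^1,E)\otimes\psi .
\end{equation}
Likewise $\tH^q$ is the cohomology of a curve of finite level with coefficients in a local system $\cC$ of continuous functions on an open subgroup of $\check G$, with central character $\psi$. It differs from the $\psi$-eigenspace of Emerton's completed cohomology only by terms that come from characters of the reduced norm.

We normalize the Shimura datum so that the curve is uniformized by $\cM$, and $\rho$ so that the Eichler--Shimura relation is its Cayley--Hamilton identity. The filtration of $D_{\dR,\sigma}(\rho_v)$ then jumps at $-k_\sigma-r_\sigma$ and $1-r_\sigma$. A representation $\Xi$ of $G$ defines a pro-\'etale sheaf $\cF_\Xi$ on $\PP$. Let $C$ be a completed algebraic closure of $L$. \v Cerednik uniformization gives
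\begin{equation}\label{eq:scholze}
H^q(\PP_C,\cF_{\cA})=\tH^q,
\end{equation}
equivariantly for $\check G$, the Weil group $W_L$ and the Hecke operators \cite[Theorem 6.2]{Sch18}.

Let $\TT$ be the completed spherical Hecke algebra of $\cA$ with $p$ inverted. It is Noetherian and acts on everything constructed from $\cA$. Its completion $R$ at $\fp$ carries a deformation $\rho_R$ of $\rho$ with fixed determinant. For a complex $M$ of $\TT$-modules, let $M_\fp$ be its local cohomology at $\fp$, that is, the colimit of the Koszul complexes on powers of generators of $\fp$.

If $M$ is an admissible locally analytic representation, then $M_\fp=M[\fp^\infty]$ lies in degree $0$. Indeed, $M$ is a colimit of duals of Noetherian Banach modules \cite{ST}, and on each of these the higher Koszul homology is pro-zero. In particular $M\mapsto M[\fp^\infty]$ is exact on such representations. We abbreviate $(\cA^\la)_\fp$ to $\cA_\fp$. The Eichler--Shimura relation and \cite{BLR} give
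\[
(\tH^{1,\la})_\fp=\rho_R\otimes_R\cT,\qquad \cT[\fp]=\tau,
\]
for a representation $\cT$ of $\check G$ over $R$.

\begin{lemma}\label{lem:acyc}
We have $(\tH^{q,\la})_\fp=0$ for $q\ne1$. For $M=\cA_\fp$ and $M=\cT$, each $c_\sigma$ is surjective on $M$, and $\Ext^q_{\fs_J}(V_J,M)=0$ for $q>0$ and all $J$.
\end{lemma}

\begin{proof}
On $\cC^\la(K^1,E)$ the Ext groups vanish by the Poincar\'e lemma. There $c_\sigma$ is surjective, because it has closed image and is not a zero divisor in the distribution algebra. By \eqref{eq:cofree} this settles $\cA_\fp$.

Let $\Psi$ be $\fib(c_\sigma)$ or $R\Hom_{\fs_J}(V_J,-)$, where $J$ may be empty. Applied to the locally analytic completed cohomology complex, $\Psi$ gives the cohomology of the local system $\Psi\cC^\la$ on a compact curve. Since $\pi$ is infinite-dimensional, $\tH^0$ has no $\fp$-torsion. So it suffices to show that $H^2(\Psi\cC^\la)$ has none.

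By Poincar\'e duality and strong approximation, a functional on this group is a functional on $\Psi\cC^\la$ invariant under left translation by an open subgroup of $\mathrm{SL}_1(D_L)$. In the first case $e\in\fs_\sigma$ acts surjectively on $\Psi\cC^\la$, by \eqref{eq:n} and the Poincar\'e lemma. In the second case $e\in\fs_j$ does, for any $j\notin J$. Thus $H^2=0$ unless $J=\Sigma$. In that case it is the classical $H^2$, which comes from characters.
\end{proof}

We use Fontaine's theory of almost de Rham representations \cite{Fon}, with Artinian coefficients as in \cite[\S3.1]{BHS}. It attaches to $\rho_R$ and $\sigma$ a free $R$-module $\mathbf D_\sigma=Re_+\oplus Re_-$ with Hodge line $Re_-$, and an operator $\nu$ of trace zero:
\[
\nu e_+=s_\sigma e_++N_\sigma e_-,\qquad \nu e_-=-s_\sigma e_-,\qquad s_\sigma,N_\sigma\in\fp R.
\]
A deformation is de Rham at $v$ exactly when all $s_\sigma$ and $N_\sigma$ vanish on it.

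\begin{lemma}\label{lem:galois}
\begin{enumerate}
\item[(1)] On $\cT$, the operator $c_\sigma$ is $s_\sigma$ times a unit of $R$.
\item[(2)] If $H^1_f(F,\ad^0\rho)=0$, the elements $s_\sigma,N_\sigma$ $(\sigma\in\Sigma)$ generate $\fp R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Sen operator $\Theta$ of $\tH^{1,\la}$ at $\sigma$ satisfies $(2\Theta-\kappa)^2=\Cas+1$ for a constant $\kappa$ determined by $\psi$; see \cite[Theorem 5.1.8]{Pan1} and \cite[Theorem 7.2.1]{RC}. Apply this to both Sen weights of $\rho_R$. We find that $\kappa$ is their sum and that $\Cas+1=(k+1\pm2s_\sigma)^2$ on $\cT$.

(2) Consider a first order deformation given by a map from $R$ that kills these elements. It is de Rham at $v$. Let $w\ne v$ be another place above $p$. The classical forms with the weight of $\pi$ are dense in $\cA$. So the completed group algebra of $\Gal_F$ over the integral Hecke algebra, modulo the kernel of the trace form, embeds in the product of their matrix algebras. Our deformation factors through this compact ring, because $\rho$ is absolutely irreducible. Each finite quotient of a lattice in it is therefore a subquotient of a finite sum of classical representations. At $w$ these have fixed weights and become semistable over a fixed extension. By Liu's theorem on limits of torsion semistable representations \cite{Liu}, the deformation is de Rham at $w$.

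Its class thus lies in $H^1_g(F,\ad^0\rho)$. This group equals $H^1_f$, since the Weil--Deligne representations of $\rho$ are generic. So the deformation is trivial, and we conclude because $R$ is topologically generated by traces.
\end{proof}

\subsection{Locally analytic vectors on the Lubin--Tate tower}

Fix $\sigma$ and use it to view $L\subset E\subset\bE\subset C$. Let $I$ be the absolute Galois group of $\bE$. We let $G$ act on $\cM$ on the right. The crystalline comparison map for the universal formal module \cite{SW}, decomposed along $\Sigma$, gives matrices
\[
A_j\in\mathrm M_2(\BB_\dR^+(\cM)),\qquad A_j(\check gPg)=j(\check g)\,A_j(P)\,j(g).
\]
For $j\neq\sigma$ the matrix $A_j$ is invertible. For $A=A_\sigma$, the element $t=\det A$ generates $\ker\theta$. The matrix $\theta(A)$ has rank one. Its image is $\pi_{\mathrm{GM}}$, and its kernel is the Hodge--Tate period, which makes $\cM$ a $\check G$-torsor over the Drinfeld half plane $\cH$. Put
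\[
a=A_{11},\qquad x=A_{12}/a,\qquad z=A_{21}/a.
\]

By \cite[\S23]{GH} we can choose the coordinate $z$ so that $\check G$ permutes the discs $U_1=\{|z|\le1\}$ and $U_2=\{|z|\geq1\}$ of $\PP$, and both discs lift to the Lubin--Tate space of level $K=\GL_2(\cO_L)$. Let $U$ denote $U_1$, $U_2$ or $U_{12}=U_1\cap U_2$. We get affinoid perfectoid $K$-torsors $\tU\sim\varprojlim\tU_N$ over $U$, stable under $\cO_{D_L}^\times$. Over $U_1$ the function $a$ is a unit. We write formulas over $U_1$; over $U_2$ one exchanges the rows of $A$.

Let $\BB_e$ be the sheaf of functions on the Fargues--Fontaine curve of $L$ with poles at $\infty$, so that $0\to L\to\BB_e\to\BB_\dR/\BB_\dR^+\to0$ is exact. Tensor products with $\BB_e$ are over $L$. It is convenient to shift the filtration, and we put
\[
\BB^{i,m}=\Fil^{i-k-r}\BB_\dR/\Fil^{m-k-r}\BB_\dR .
\]

\begin{theorem}[Dospinescu--Rodr\'iguez Camargo, Scholze]\label{thm:DRC}
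\begin{enumerate}
\item[(1)] The space $\hO(\tU_C)$ has no higher locally analytic vectors for $K$. Its locally analytic vectors are killed by the line of nilpotent matrices in $\fs\otimes\hO$ with image in $\ker\theta(A)$. The derived locally analytic vectors of $\BB^{i,m}(\tU_C)$ for $G$ and for $\check G$ coincide.
\item[(2)] For $\mathbb M=\BB^{i,m}$ or $\BB_e$ we have $H^q(\PP_C,\cF_{\cA^\la}\ho\mathbb M)=\tH^{q,\la}\ho\mathbb M(C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is in \cite{DRC}; see its introduction and Corollary 5.1.9. The analogue of (2) with constant coefficients is \eqref{eq:scholze} combined with \cite[Theorem 5.3.6]{DRC}. For $\hO$ it follows from (1) and the primitive comparison theorem \cite[Theorem 3.2]{Sch18}; see also \cite{Xia2}. The stated cases follow by d\'evissage.
\end{proof}

We need to descend (1) to $\bE$. The expansions below follow the method of \cite{BC,Pan1}. Let $\eta$ be the tuple formed by $a$, $x$ and the entries of the $A_j$ for $j\ne\sigma$, all taken modulo $t$. Put $u=\theta(t/t_{\mathrm{cyc}})$, where $t_{\mathrm{cyc}}$ is Fontaine's element. For each $n$ choose $N=N(n)$ and approximations $\eta_n$ and $u_n$ of $\eta$ and $u$ at level $N$. We require that $\eta-\eta_n$ and $u/u_n-1$ have norm at most $|p|^{n+1}$, that $\eta_n$ is defined over $\bE$, and that $u_n$ is defined over a finite extension.

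\begin{lemma}\label{lem:exp}
The space $\hO(\tU)$ has no higher locally analytic vectors, and
\begin{align*}
\hO(\tU_C)^\la&=\varinjlim_n\cO(\tU_{N,C})\langle p^{-n}(\eta-\eta_n),\,p^{-n}\log(u/u_n)\rangle,\\
\hO(\tU)^\la&=\varinjlim_n\cO(\tU_{N})\langle p^{-n}(\eta-\eta_n)\rangle.
\end{align*}
\end{lemma}

\begin{proof}
The functions $(\eta,u)$ are coordinates of an equivariant map from $\tU_C$ to a homogeneous space of $\prod_\Sigma\GL_2$. The Lie algebra of the stabilizer is the nilpotent line of Theorem \ref{thm:DRC}(1). So for a locally analytic $\phi$ and $g$ near $1$, the value $\phi(Pg)$ is a convergent power series in $(\eta,u)(Pg)$, with coefficients in $\hO(\tU_C)$. This series does not change when $P$ moves under a small subgroup of $K$. Expanded around $(\eta_n,u_n)$, it has smooth coefficients, and these come from finite level. The coefficients are determined by the derivatives of $\phi$. This gives the first formula.

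Since $\tU$ is affinoid perfectoid, the derived locally analytic vectors of $\hO(\tU)$ are $R\Gamma(I,\hO(\tU_C)^\la)$. An open subgroup of $I$ fixes $\eta$ and translates $\lambda=\log(u/u_n)$ by $-\log\chi_{\mathrm{cyc}}$. By Tate's normalized traces, the cohomology of small open subgroups is computed by $d/d\lambda$ on the series defined over finite extensions of $\bE$. This operator is surjective in the colimit, and its kernel consists of the series without $\lambda$. Finite Galois descent finishes the proof.
\end{proof}

Let $\BB^\la=\varprojlim_m(\BB_\dR^+/t^m)(\tU)^\la$, and define $\BB^\la_C$ in the same way over $C$. For $Y$ in the Lie algebra of $G$, let $R_Y$ be the derivative along right multiplication by $Y$. We extend it linearly to matrices $Y$ with entries in these rings. Let $L_{\check Y}$ be the derivative along left multiplication.

\begin{proposition}\label{prop:weyl}
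For $\check Y$ in the $j$-component of the Lie algebra of $\check G$,
\begin{equation}\label{eq:LR}
\det(A_j)\,L_{\check Y}=R_{\adj(A_j)\check YA_j}\quad\text{on }\BB^\la_C .
\end{equation}
The ring $\BB^\la$ has commuting derivations dual to the entries of the $A_j$. Through them, both Lie algebras act by the usual vector fields on $\prod_\Sigma\mathrm M_2$. In particular, their Casimir operators agree.
\end{proposition}

\begin{proof}
Let $\delta$ be a continuous derivation of $\BB^\la$ over $\bE$, or of $\BB^\la_C$ over $B_\dR^+$, that kills all these entries. We claim that $\delta=0$. If $\delta$ is divisible by $t^m$, then $t^{-m}\delta$ induces a continuous derivation modulo $t$. It kills $\eta$ and $z$, and over $C$ also $u$. It kills $\cO(\tU_N)$, because $z$ is an \'etale coordinate. So it vanishes by Lemma \ref{lem:exp}, and the claim follows by induction on $m$.

The claim gives \eqref{eq:LR}. By the second formula of Lemma \ref{lem:exp}, $R_Y$ vanishes on $\BB^\la/t$ whenever $\theta(AY)=0$. Hence $\det(A_j)^{-1}R_{\adj(A_j)Y}$ is a derivation of $\BB^\la$, also for $j=\sigma$. Letting $Y$ run over the elementary matrices gives the dual derivations. The remaining identities follow from the claim.
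\end{proof}

\subsection{Twisted $\cD$-modules on the flag variety}

We only use sections over $U_1,U_2,U_{12}$, and the \v Cech complex
\[
\check C\cF=[\cF(U_1)\oplus\cF(U_2)\to\cF(U_{12})].
\]
Let $\cD_\alpha$ be the ring of differential operators on $\cO(\alpha)$. On a $\cD_\alpha$-module, the algebra $\fs$ of $\check G$ acts by
\begin{equation}\label{eq:sl2}
f=-\partial_z,\qquad h=2z\partial_z-\alpha,\qquad e=z^2\partial_z-\alpha z .
\end{equation}
For a $\cD_k$-module $\cF$ put $\cF^-=\cF(-2k-2)$. Bol's operator $\bar d=\partial_z^{k+1}:\cF\to\cF^-$ is $\fs$-linear.

A \emph{test point} is a point $P\in\cM(Q)$, with $Q$ affinoid perfectoid, lying over some $y\in U_1(Q)$. We call $\cF$ \emph{flat} if, for each test point, the equation of $y$ is injective on every $\cF(U)\ho_{\bE}Q$, and its cokernels over $U_2$ and $U_{12}$ agree. Let $\cF_y$ be its cokernel over $U_1$.

A subscript $Q$ denotes completed extension of scalars. On a module $M_Q$ we take $\bw_\pm$ with respect to the Borel subalgebra fixing $\ker\theta(A(P))$, and $\check\bw_\pm$ with respect to the one fixing $y$. Both are conjugate over $Q$ to the standard one. The next lemma is the rank one case of a standard computation in Beilinson--Bernstein localization; compare \cite[\S5]{Pan1}.

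\begin{lemma}\label{lem:gysin}
Let $\cF$ be a flat $\cD_k$-module.
\begin{enumerate}
\item[(1)] The classes of simple poles at $y$ give isomorphisms
\[
\gamma:\cF_y[-1]\xrightarrow{\sim}\check\bw_-(\check C\cF_Q),\qquad \gamma^-:\cF_y[-1]\xrightarrow{\sim}\check\bw_+(\check C\cF^-_Q),
\]
and $\bar d\gamma=\pm\check\beta\gamma^-$.
\item[(2)] The cohomology of $\mathrm{DR}(\cF)=\fib(\bar d:\check C\cF\to\check C\cF^-)$ is $V$-isotypic. After extension of scalars to $C$,
\[
\Hom_{\fs}(V,H^q\mathrm{DR}(\cF))\cong\Ext^{q+1}_{\mathfrak U}(V,\check C\cF^-).
\]
\end{enumerate}
Both statements persist after applying local cohomology, Koszul complexes or Lie algebra cohomology for $\cD_k$-linear operators on $\cF$.
\end{lemma}

\begin{proof}
(1) Translate $z$ so that $y$ is $z=0$. Let $\mathcal G$ be $\cF_Q$ or $\cF^-_Q$, with twist $\alpha=k$ or $-k-2$. On $\mathcal G(*y)$ we have
\[
h-\alpha=2z^{-1}e=2ez^{-1}+2 .
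\]
So in \eqref{eq:n} only the summand of weight $\alpha$ survives for $\mathcal G(*y)$. By \eqref{eq:sl2}, the \v Cech complex of $\mathcal G(*y)/\mathcal G$ is $M(-\alpha-2)\otimes\cF_y$, generated by the simple poles. Its summand of weight $-\alpha-2$ in \eqref{eq:n} is $\cF_y$. This gives $\gamma$ and $\gamma^-$. On polar parts $\bar d$ is $\pm f^{k+1}$, which is the inclusion $M(-k-2)\subset M(k)$.

(2) On sections, the kernel and cokernel of $\bar d$ are $\mathfrak U$-modules killed by $f^{k+1}$ or by $e^{k+1}$. They are therefore $V$-isotypic. By (1),
\[
\check\bw_-\mathrm{DR}(\cF)_Q=\fib(\check\beta)=R\Hom_{\mathfrak U}(V,\check C\cF^-_Q).
\]
Now use $\check\bw_-V=E[-1]$. All the maps are functorial in $\cF$ at the level of complexes, which gives the last assertion.
\end{proof}

For a locally analytic representation $\Xi$ of $G$ with central character $\psi$, put
\[
\cB^{i,m}(\Xi)(U)=(\BB^{i,m}(\tU)\ho\Xi)^K .
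\]
A section $\Phi$ is locally analytic in the first factor, and $R_Y\Phi=-Y\cdot\Phi$. It has the form $t^{i-k-r}\phi$, where $\phi$ is homogeneous of degree $k-2i$ in $A$. By Proposition \ref{prop:weyl}, $\cB^{i,i+1}(\Xi)$ is a $\cD_{k-2i}$-module. Put
\[
\cO_+=\cB^{0,1}(\cA^\la),\qquad\cO_-=\cB^{k+1,k+2}(\cA^\la).
\]
Bol's operator in the variable $x$, namely $\phi\mapsto a^{-2k-2}\partial_x^{k+1}\phi$, is a $\cD_k$-linear map $d:\cO_+\to\cO_-(2k+2)$.

\begin{lemma}\label{lem:O}
\begin{enumerate}
\item[(1)] Let $\Xi=\cA^\la\otimes W$, with $W$ an algebraic representation of $\mathrm{PGL}_2$. Then $\check C\cB^{i,m}(\Xi)$ computes $R\Gamma(\PP_{\bE},\cF_\Xi\ho\BB^{i,m})$. The same holds over $C$.
\item[(2)] The modules $\cO_\pm$ are flat. Evaluation at $P$ identifies $(\cO_\pm)_y$ with $\bw_\pm(\cA^\la[c]_Q)$, and $d$ with $\beta$ up to a unit. For $j\neq\sigma$ it matches the two actions of $\fs_j$ through conjugation by $A_j(P)$.
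\item[(3)] The map $d$ is surjective on sections, with kernel $\cV((\cA^\la)^\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cohomology over $U$ is $R\Gamma(K,\BB^{i,m}(\tU)\ho\Xi)$. By \eqref{eq:cofree} and Lemma \ref{lem:exp}, it is a direct summand of a finite sum of copies of $R\Gamma(Z_0,\BB^{i,m}(\tU)^\la\otimes\psi)$. The centre acts by independent vector fields in the coordinates $\eta$. So this complex lies in degree $0$ by the Poincar\'e lemma. The argument over $C$ is the same.

(2) By Lemma \ref{lem:exp}, $\hO(\tU)^\la$ is a colimit of direct summands of orthonormalizable $\cO(U)$-modules. For $P\in\tU(Q)$, the map $\phi\mapsto(g\mapsto\phi(Pg))$ identifies its base change to $Q$ with the functions $K\to Q$ that are locally power series in $\eta(Pg)$. These are the locally analytic functions killed by the Lie algebra of the stabilizer of $\theta(A(P))$. By the Poincar\'e lemma, this base change commutes with taking $Z_0$-eigenspaces.

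Hence $\cO_\pm$ is flat, and its fibre is the space of highest weight vectors in $\cA^\la_Q$ whose weight is the degree of $\phi$. By the Poincar\'e lemma this space is $\bw_\pm(\cA^\la[c]_Q)$. The operator $\partial_x$ is $R_Y$ for a nilpotent $Y$ opposite to the Borel subalgebra, so $d$ becomes $\beta$. The last claim is \eqref{eq:LR}.

(3) A section is killed by $d$ exactly when its values are also killed by $f^{k+1}$, that is, when they are $V$-isotypic. For surjectivity, \eqref{eq:cofree} reduces us to $\partial_x$ on a $Z_0$-eigenspace of $\hO(\tU)^\la$. Integrate the expansion of Lemma \ref{lem:exp} term by term, and average over a finite group.
\end{proof}

\begin{lemma}\label{lem:V}
Let $\Xi=\Xi^\sigma=V\otimes\Xi_0$. There is a flat $\cD_0$-module $\cV_0$ with $\cV(\Xi)=\cV_0(k)$. It is exact in $\Xi$ and commutes with filtered colimits. The complex $R\Gamma(U,\cF_\Xi\ho\BB^{i,i+1})$ is an iterated extension of copies of $\cV_0(k-2i)(U)$. There is one copy in each of the degrees $0,1$ if $0\le i\le k$, and one in each of the degrees $1,2$ if $1\le i\le k+1$.
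\end{lemma}

\begin{proof}
Write $\Xi_0$ as a colimit of Banach representations $\Xi_n$ of $K$. Near $1$, the action on $\Xi_n$ comes from a rigid analytic subgroup of $\prod_{j\ne\sigma}\GL_2$. Approximate $A'=(\theta A_j)_{j\ne\sigma}$ by a matrix $A'_N$ of finite level, so well that $A'^{-1}A'_N$ lies in this subgroup. The operator $A'^{-1}A'_N$ then trivializes $\cF_{\Xi_n}\ho\hO$ over $\tU_N$, functorially in $\Xi_n$. Finite Galois descent and passage to the colimit give $\cV_0$, with $\cF_{\Xi_0}\ho\hO=\cV_0\ho_{\cO}\hO$.

The kernel of $\theta(A)$ filters $\cF_V\otimes\BB^{i,i+1}$. The graded pieces are $\cO(k-2n)\otimes\hO(i-n)$ for $0\le n\le k$, where the last twist is a Tate twist. By \cite[Proposition 6.16]{Sch13}, the cohomology of $\hO(m)$ on $U$ is $\cO$ in degrees $0,1$ for $m=0$, is $\Omega^1$ in degrees $1,2$ for $m=1$, and vanishes otherwise.
\end{proof}

\subsection{Cohomology of the intertwining operator}

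The next proposition is Pan's description of the Fontaine operator \cite{Pan2}; see \cite{Jia1,Jia2} for much more general versions. We give a short proof in our setting, using the construction of invariant operators on a light cone from \cite{GJMS}.

\begin{proposition}\label{prop:fontaine}
The vectors $e_\pm$ identify both complexes $(\check C\cO_\pm)_\fp$ with $\cT[c]\ho\bE$, placed in degree $1$. Under these identifications, $\bar dd$ is a unit times $N_\sigma$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:DRC}(2) and Lemma \ref{lem:O}(1), the complex $\check C\cB^{i,m}(\cA^\la)_\fp$ is the $I$-cohomology of $\rho_R\otimes_R\cT\ho\BB^{i,m}(C)$, shifted by one. This is computed by $\nu$ on the corresponding subquotient of $\mathbf D_\sigma\otimes_R\cT\ho\bE$. By Lemmas \ref{lem:acyc} and \ref{lem:galois}, $s_\sigma$ is surjective on $\cT$ with kernel $\cT[c]$. The first claim follows.

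On $\mathrm M_2$ let $\mathsf E$ be the Euler operator and $\Box=\partial_{11}\partial_{22}-\partial_{12}\partial_{21}$. In the coordinates $a,x,z,t$ one computes
\[
\Box=(a\partial_a+t\partial_t+2)\partial_t-a^{-2}\partial_x\partial_z,\qquad [\Box,t]=\mathsf E+2,\qquad \Cas=\mathsf E(\mathsf E+2)-4t\Box .
\]
By Proposition \ref{prop:weyl} these identities hold on $\BB^\la$. Put $q=\prod_{i=0}^k\bigl(\Cas-(k-2i)(k-2i+2)\bigr)$. For $\phi$ of degree $k$, the third identity gives
\[
q\phi=(-4t)^{k+1}\Box^{k+1}\phi .
\]
Since $\sum_{i=0}^k(k-2i)=0$, the second identity shows that $\Box^{k+1}\phi$ modulo $t$ depends only on $\phi$ modulo $t$. So we may replace $\phi$ by $\sum_i(-t)^i\partial_t^i\phi/i!$, which is killed by $\partial_t$. The first identity then gives $\Box^{k+1}\phi\equiv\pm\bar dd\phi$ modulo $t$. Thus, up to a nonzero constant, $q$ acts on $\cB^{0,k+2}(\cA^\la)$ as the composite
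\[
\cB^{0,k+2}\to\cO_+\xrightarrow{\bar dd}\cO_-\to\cB^{0,k+2}.
\]

Given $w\in\cT[c]$, choose $w'\in\cT$ with $s_\sigma w'=N_\sigma w$. Then $e_+\otimes w+e_-\otimes w'$ is killed by $\nu$, so it lifts $w$ to $\cB^{0,k+2}$. The factor $c$ of $q$ sends this lift to a unit times $e_-\otimes N_\sigma w$. The other factors act on $\cT[c]$ by nonzero constants.
\end{proof}

In the next proposition, $\Psi$ is any composite of Koszul complexes for elements of $\TT$ or for $c_j$, and of functors $R\Hom_{\fs_j}(V_j,-)$, always with $j\ne\sigma$. The identity functor is allowed.

\begin{proposition}\label{prop:factor}
Suppose that $\Psi R\Hom_\fs(V,M)$ lies in degree $0$ for $M=\cA_\fp$ and $M=\cT$. Then at each test point there are $\TT$-linear isomorphisms
\[
W_\pm:=\Psi\bw_\pm(\cA_\fp[c]_Q)\cong\Psi\check\bw_\mp(\cT[c]_Q).
\]
These complexes lie in degree $0$. The maps $\beta:W_+\to W_-$ and $\check\beta:W_-\to W_+$ are surjective, and both composites equal $N_\sigma$ up to a unit.
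\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:gysin}(1) to $\cO_+$ and to $\cO_-(2k+2)$. Then use Lemma \ref{lem:O}(2) and Proposition \ref{prop:fontaine}. This gives the isomorphisms, and shows that $\check\beta\beta=N_\sigma$ up to a unit.

By hypothesis the fibres of $\beta$ and $\check\beta$ lie in degree $0$. So does the fibre of $N_\sigma$ on $W_+$. Hence $N_\sigma$ is surjective on $H^0W_+$ and injective on $H^qW_+$ for $q>0$. It is also locally nilpotent, so $H^qW_+=0$ for $q>0$. It follows that $W_-$ lies in degree $0$ and that $\beta$ and $\check\beta$ are surjective. Finally $\beta\check\beta\beta=N_\sigma\beta$ up to a unit, and $\beta$ is surjective.
\end{proof}

By Lemma \ref{lem:acyc}, the hypothesis holds when $\Psi$ is the identity. We draw two consequences. Since $N_\sigma$ kills $\ker\check\beta$, and since $\ker\beta$ embeds in $\cT_Q$,
\begin{equation}\label{eq:kills}
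N_\sigma\cT^\sigma=0,\qquad c_j\Pi^\sigma=0\quad\text{for all }j\in\Sigma .
\end{equation}

\section{Applications to the $p$-adic Langlands program for $D_L^\times$}\label{sec:appl}

\subsection{Regular sequences in the Hecke algebra}

Choose $T_j\in\fp$ with $T_j\equiv N_j$ modulo $\fp^2R$. For $J\subset\Sigma$, let $\Psi_J(M)$ be the Koszul complex of the operators $(c_j,T_j)_{j\in J}$ on
\[
R\Hom_{\fs_{\Sigma\setminus J}}(V_{\Sigma\setminus J},M).
\]
For $\sigma\notin J$, let $\Psi_J^\sigma$ be the same functor with no condition imposed at $\sigma$. Thus $\Psi_J=\Psi_J^\sigma R\Hom_{\fs_\sigma}(V_\sigma,-)$.

\begin{proposition}\label{prop:regular}
Let $J\neq\Sigma$. Then $\Psi_J(\cA_\fp)$ and $\Psi_J(\cT)$ lie in degree $0$, and $\Psi_J(\cA_\fp)$ is killed by $\fp$.
\end{proposition}

\begin{proof}
For $J=\emptyset$ use Lemma \ref{lem:acyc} and the semisimplicity of classical forms. So we may assume $L\ne\Qp$. By (S), Lemma \ref{lem:galois}(2) and Nakayama's lemma, $\fp R$ is generated by the $s_j$ together with one of $N_j,T_j$ for each $j$.

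Suppose that both complexes lie in degree $0$ for $J$, and let $\sigma\notin J$. Apply Proposition \ref{prop:factor} with $\Psi=\Psi^\sigma_J$, at the universal test point $Q=\hO(\tU_1)$. By Lemma \ref{lem:galois}(1) and \eqref{eq:kills}, the modules $W_\pm$ are killed by all $s_j$, by $T_j$ for $j\in J$, and by $N_j$ for $j\notin J\cup\{\sigma\}$. In the quotient of $R$ by these elements, each of $N_\sigma$ and $T_\sigma$ generates the maximal ideal. So $\fp$ kills $\Psi_J(\cA_\fp)_Q=\ker\beta$, and $T_\sigma$ is surjective on $W_\pm$.

Put $J'=J\cup\{\sigma\}$. By \eqref{eq:n}, the fibre of $e$ on $\Psi_{J'}(\cA_\fp)_Q$ is the fibre of $T_\sigma$ on $W_+\oplus W_-$, which lies in degree $0$. So for $q>0$ the operator $e$ is bijective on $H^q\Psi_{J'}(\cA_\fp)_Q$. Now $H^q\Psi_{J'}(\cA_\fp)$ is the $\fp$-power torsion of the admissible representation $H^q\Psi_{J'}(\cA^\la)$ of $G$. Let $\Xi$ be its $\fp$-torsion. Then $e$ is bijective on $\Xi_Q$.

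Taking $\cO_{D_L}^\times$-invariants, we see that the universal nilpotent element is bijective on $\Xi\ho\cO(Y)$, where $Y\subset\cH$ is the image of $\tU_1$. The $G$-translates of $Y$ cover $\cH$. Proposition \ref{prop:cass} gives $\Xi=0$, hence $H^q\Psi_{J'}(\cA_\fp)=0$.

For $\cT$ the same argument makes the universal nilpotent element $\epsilon$ bijective over all of $\PP$. For a vector $w$ in the corresponding $\Xi$, the section $\epsilon^{-1}w$ is then a global section of $\Xi\ho\cO(-2)$. It must vanish, so $w=0$. This completes the induction.
\end{proof}

From now on $J=\Sigma\setminus\{\sigma\}$ and $\Psi=\Psi_J^\sigma$, which is a Koszul complex. By Proposition \ref{prop:regular} and \eqref{eq:kills},
\begin{equation}\label{eq:resolution}
V\otimes\Psi_J(\cA_\fp)=\Pi^\sigma .
\end{equation}

\subsection{Structure of the Hecke eigenspaces}

The inclusion $\cV(\Pi^\sigma)\subset\cO_+$ and Proposition \ref{prop:fontaine} give a $\check G$-equivariant map
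\[
\varrho:\widetilde\tau_\sigma(\Pi^\sigma)\to\tau\ho\bE .
\]
They also show that $H^0(\PP,\cV(\Pi^\sigma))=0$.

\begin{theorem}\label{thm:surj}
The map $\varrho$ is surjective, and its kernel is $V$-isotypic. Moreover
\[
H^0\Psi(\cT[c])[N_\sigma]=\tau,\qquad V\otimes\Psi_J(\cT)=\tau^\sigma.
\]
\end{theorem}

\begin{proof}
Lemma \ref{lem:O}(3) gives a triangle
\[
\check C\cV((\cA^\la)^\sigma)\to\fib(\bar dd:\check C\cO_+\to\check C\cO_-)\to\mathrm{DR}(\cO_-(2k+2)).
\]
Take local cohomology at $\fp$ and apply $\Psi$. The first term becomes $\check C\cV(\Pi^\sigma)$, by \eqref{eq:resolution} and the exactness of $\cV$. The second has $H^1=H^0\Psi(\cT[c])[N_\sigma]\ho\bE$, by Proposition \ref{prop:fontaine}. By Lemma \ref{lem:gysin}(2), the third has $V$-isotypic cohomology, with multiplicity spaces $H^q\Psi_J(\cT)$ over $C$. So it lies in degree $0$.

Hence $\widetilde\tau_\sigma(\Pi^\sigma)$ maps onto $H^0\Psi(\cT[c])[N_\sigma]\ho\bE$, with $V$-isotypic kernel. The space $H^0\Psi(\cT[c])[N_\sigma]$ is therefore killed by $\fp$. It contains $\tau$, so it equals $\tau$. The last formula now follows from \eqref{eq:kills}.
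\end{proof}

To identify the kernel we compute Scholze's functor on $\Pi^\sigma$. Define
\begin{align*}
S_e(\Xi)&=H^1(\PP_C,\cF_\Xi\ho_L\BB_e),\\
S_\dR(\Xi)&=\varprojlim_mH^1(\PP_C,\cF_\Xi\ho\BB^{-\infty,m}),\\
\mathbb D(\Xi)&=\varprojlim_mH^1(\PP_{\bE},\cF_\Xi\ho\BB^{-\infty,m}).
\end{align*}
There are natural maps $S_e\to S_\dR\leftarrow\mathbb D$. Put $B_e=\BB_e(C)$.

\begin{proposition}\label{prop:compare}
The inclusion $\Pi^\sigma\subset\cA_\fp$ induces isomorphisms
\begin{align*}
S_e(\Pi^\sigma)&\cong(\rho_v\otimes\tau^\sigma)\ho_LB_e,\\
S_\dR(\Pi^\sigma)&\cong\varprojlim_m(\rho_v\otimes\tau^\sigma)\ho B_\dR/\Fil^m,\\
\mathbb D(\Pi^\sigma)&\cong D_{\dR,\sigma}(\rho_v)\otimes\tau^\sigma\ho\bE .
\end{align*}
\end{proposition}

\begin{proof}
Compute $\Psi_J$ with the Chevalley--Eilenberg complex. Then \eqref{eq:resolution} is a finite resolution of $\Pi^\sigma$ by terms $\cA_\fp\otimes W$, where $W$ is a sum of representations $\End V\otimes\bigwedge^q\fs^*$ of $\mathrm{PGL}_2$. Its differentials are built from the $T_j$, the $c_j$, equivariant maps between the $W$, and the action map $\cA_\fp\otimes\fs\to\cA_\fp$. By Theorem \ref{thm:surj}, the same formulas for $\check G$ resolve $\rho_v\otimes\tau^\sigma$ by terms $(\tH^{1,\la})_\fp\otimes\check W$.

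Away from $\infty$, the two bundles on the Fargues--Fontaine curve parametrized by $\cM$ are isomorphic, and so are their endomorphism algebras. This gives $W_L$-equivariant tensor isomorphisms $\cF_W\otimes_L\BB_e\cong\check W\otimes_L\BB_e$. Over $\BB_\dR$ they are conjugation by $A$. They therefore also identify the pro-systems $(\cF_W\otimes\BB^{-\infty,m})_m$ and $(\check W\otimes\BB^{-\infty,m})_m$.

By Theorem \ref{thm:DRC}(2), with either kind of coefficients, each term of the first resolution has cohomology only in degree $1$. That cohomology is the corresponding term of the second resolution, tensored with the period ring.

We check that the differentials match. By \eqref{eq:LR}, the action map sends a section $\Phi\otimes A^{-1}\check YA$ to $-L_{\check Y}\Phi$, and this is the action of $\check Y$ on $\Phi$. The operators $c_j$ match by \eqref{eq:LR} as well. By Lemma \ref{lem:O}(1), the differentials agree over $B_\dR$. They agree over $B_e$ because $E\otimes_LB_e$ embeds in $E\otimes_LB_\dR$, whose factors are permuted transitively by $W_L$.

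This proves the first two isomorphisms. It also shows that the pro-system of geometric $H^0$ is zero. The third isomorphism follows by taking $I$-invariants.
\end{proof}

\begin{theorem}\label{thm:hodge}
There is an isomorphism $\mathbb D(\Pi^\sigma)\cong\widetilde\tau_\sigma(\Pi^\sigma)^\sigma$, functorial in the $G$-representation $\Pi^\sigma$. Under it, $\ker\varrho=\Fil_\sigma\otimes\,\tau^\sigma\ho\bE$.
\end{theorem}

\begin{proof}
Write $\cV=\cV(\Pi^\sigma)$. By Lemma \ref{lem:V}, the graded pieces with $i<0$ or $i>k+1$ have no cohomology over $\bE$. So $\mathbb D(\Pi^\sigma)$ is computed with $\BB^{0,k+2}$.

We know that $H^0(\cV)=0$. Since $\cV^-$ embeds in $\cV$, also $H^0(\cV^-)=0$. Hence the piece $i=0$ has $H^1=\widetilde\tau_\sigma(\Pi^\sigma)$, and the piece $i=k+1$ has $H^1=0$ and $H^2=H^1(\cV^-)$. On the cohomology of the pieces $1\le i\le k$ the operator $c$ is invertible, while it kills $\mathbb D(\Pi^\sigma)$ and $\widetilde\tau_\sigma(\Pi^\sigma)$. Reduction modulo $t$ therefore gives an exact sequence
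\[
0\to\mathbb D(\Pi^\sigma)\to\widetilde\tau_\sigma(\Pi^\sigma)\to H^1(\cV^-).
\]

The first term is $V$-isotypic by Proposition \ref{prop:compare}. The last contains no copy of $V$, by Lemma \ref{lem:gysin}(2) with $q=0$. This proves the first claim. By functoriality, $\varrho$ restricts on $\mathbb D(\Pi^\sigma)$ to the projection onto $(D_{\dR,\sigma}/\Fil_\sigma)\otimes\tau^\sigma\ho\bE$. Since $\ker\varrho$ is $V$-isotypic, the second claim follows.
\end{proof}

\subsection{Morphisms between eigenspaces}

Primes now refer to a second set of global data satisfying (S), with the same $L$ and the same weight at $v$.

\begin{theorem}\label{thm:hom}
For each $g\in\Hom_{\check G}(\tau,\tau')$ there is a unique $\phi\in\Hom_G(\Pi^\sigma,\Pi'^\sigma)$ with $g\varrho=\varrho'\widetilde\tau_\sigma(\phi)$. A map $\phi$ arises in this way if and only if $\widetilde\tau_\sigma(\phi)$ sends $\ker\varrho$ into $\ker\varrho'$.
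\end{theorem}

\begin{proof}
Write $\Pi^\sigma=V\otimes\Xi_0$. At a test point $P$, the fibre of $\cV(\Pi^\sigma)$ is $\ker\beta\subset W_+$. It is $(\Xi_0)_Q$ tensored with a line that depends only on $P$ and the weight. Proposition \ref{prop:factor} embeds it in $\tau_Q$ by a map $\gamma_P$, which is $\varrho$ applied to the classes of simple poles at $y$.

Since $\check\beta$ is surjective and $\beta\check\beta=N_\sigma$ up to a unit, we have $\ker\beta=\check\beta(W_-[N_\sigma])$. By Theorem \ref{thm:surj}, $W_-[N_\sigma]$ is the space of highest weight vectors of weight $k$ in $\tau_Q$. Thus
\[
\operatorname{im}\gamma_P=f^{k+1}\{w\in\tau_Q:\ ew=0,\ hw=kw\},
\]
where $e,h,f$ are adapted to $y$. The right side involves only the representation $\tau$. So there is a unique continuous $Q$-linear map $\phi_P:(\Xi_0)_Q\to(\Xi_0')_Q$ with $g\gamma_P=\gamma'_P\phi_P$.

The same construction works over $U_2$. By uniqueness, it commutes with base change in $Q$, with the action of $G\times\check G$, and with the Weil descent to $E$. The $\phi_P$ therefore glue over $\cM$. Since $\check G$ acts trivially on $\Xi_0$ and $\Xi'_0$, they descend to compatible maps
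\[
\Xi_0\to\Xi_0'\ho\cO(Y),\qquad Y\subset\cH\text{ affinoid}.
\]
These maps are $G$-equivariant, hence $\fs$-linear. But $\fs$ kills $\Xi_0$ and $\Xi_0'$, and one of its elements acts on $\cO(Y)$ as $d/dx$. As $\cH$ is geometrically connected, the maps are constant. By Weil descent they are defined over $E$. We obtain a $G$-map $\phi:\Pi^\sigma\to\Pi'^\sigma$.

Take $P\in\cM(C)$ over $z=0$. The $\fs$-linear maps $g\varrho$ and $\varrho'\widetilde\tau_\sigma(\phi)$ agree on simple poles at $0$, hence on $\cV(\Pi^\sigma)(U_1)[1/z]$. This subspace is dense in $\cV(\Pi^\sigma)(U_{12})$, and $\tau'\ho\bE$ is Hausdorff. So the two maps are equal. The map $\phi$ is unique because $\gamma'_P$ is injective.

Conversely, if $\phi$ respects the kernels, it induces a map $\tau\ho\bE\to\tau'\ho\bE$ by Theorem \ref{thm:surj}. This map commutes with the Weil descent, so it is defined over $E$.
\end{proof}

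\subsection{Recovering the Galois representation}

\begin{lemma}\label{lem:nonzero}
We have $\tau\neq0$. If $L\neq\Qp$ or $\pi_v$ is a discrete series representation, then $\tau^\sigma\ne0$.
\end{lemma}

\begin{proof}
Let $j\in\Sigma$, and apply Proposition \ref{prop:factor} at the embedding $j$ with the functor $\Psi^j_\emptyset$. It embeds the nonzero space $\Psi_\emptyset(\cA_\fp)_Q$ of classical forms into a space of vectors of $\tau_Q$ that are algebraic at all embeddings other than $j$. So $\tau\ne0$, and if $L\ne\Qp$ we may take $j\ne\sigma$. In the discrete series case $\pi$ transfers to $D^\times$, so $\tau$ has nonzero locally algebraic vectors.
\end{proof}

\begin{theorem}\label{thm:det}
Consider two sets of global data satisfying (S), with the same $L$ and arbitrary weights. Suppose that $L\neq\Qp$ or that $\pi_v$ is a discrete series representation. If $\tau^{\oplus m}\cong\tau'^{\oplus m'}$ for some $m,m'\ge1$, then $\rho_v\cong\rho_v'$.
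\end{theorem}

\begin{proof}
The central and infinitesimal characters of $\tau$ determine the weight at $v$, so the two weights agree. All our constructions are additive, so we omit $m$ and $m'$ from the notation. Theorem \ref{thm:hom}, applied to the given isomorphism and to its inverse, gives an isomorphism $\phi:\Pi^\sigma\to\Pi'^\sigma$ that matches $\ker\varrho$ with $\ker\varrho'$. By Proposition \ref{prop:compare} it induces a $W_L$-equivariant $B_e$-linear isomorphism
\[
\alpha:(\rho_v\otimes\tau^\sigma)\ho_LB_e\xrightarrow{\sim}(\rho'_v\otimes\tau'^\sigma)\ho_LB_e .
\]

For $w\in\tau^\sigma$ and a continuous functional $\ell$ on $\tau'^\sigma$, consider the matrix coefficient
\[
\alpha_{w,\ell}\in\bigl(\Hom_E(\rho_v,\rho_v')\otimes_LB_e\bigr)^{W_L}\subset\Hom_E\bigl(D_{\dR,\sigma}(\rho_v),D_{\dR,\sigma}(\rho'_v)\bigr).
\]
Through the maps $S_e\to S_\dR\leftarrow\mathbb D$, it is also the matrix coefficient of $\mathbb D(\phi)$. By Theorem \ref{thm:hodge} it respects the Hodge lines. The two filtrations have the same jumps, so $\alpha_{w,\ell}$ lies in $\Fil^0$. As $B_e\cap B_\dR^+=L$, we get
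\[
\alpha_{w,\ell}\in\Hom_{W_L}(\rho_v,\rho'_v).
\]

The same holds for $\alpha^{-1}$. So $\alpha$ restricts to an isomorphism $\rho_v\otimes\tau^\sigma\cong\rho_v'\otimes\tau'^\sigma$ of representations of $W_L$, and these are nonzero by Lemma \ref{lem:nonzero}. Hence $\rho_v$ is a direct summand of a finite sum of copies of $\rho'_v$. Now $\rho_v$ is either indecomposable or a sum of two distinct characters, since its Hodge--Tate weights are distinct. The Krull--Schmidt theorem gives $\rho_v\cong\rho'_v$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Qp}]
Here $\tau=\tau(\rho_p)^{\oplus m}$ and $\Pi^\sigma=(\pi_p\otimes V)^{\oplus m}$, with $m=\dim(\pi^{\infty,p})^{K^p}$ \cite[\S3.3]{LSW}. By Theorem \ref{thm:hom}, the algebra $\mathrm M_m(\End\tau(\rho_p))$ embeds in $\mathrm M_m(E)$. This gives the first claim. The second is Theorem \ref{thm:det}.
\end{proof}

\begin{remark}\label{rem:local}
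Suppose that $(\ad^0\rho_v\otimes_LB_e)^{W_L}=0$, as is the case when $\pi_v$ is a discrete series representation. If $\rho_v=\rho'_v$, the coefficients $\alpha_{w,\ell}$ of any $\phi$ are scalars, so every $\phi$ respects the Hodge lines. Under this condition, $\tau\cong\tau'$ if and only if $\rho_v\cong\rho'_v$ and $\Pi^\sigma\cong\Pi'^\sigma$.
\end{remark}

\appendix

\section{A vanishing criterion for admissible representations}\label{sec:app}

We prove the variant of Casselman's theorem used in Proposition \ref{prop:regular}. Lattices and microlocalization are used as in \cite{AW}. We extend scalars to $\bE$, with uniformizer $\varpi$. A bar denotes reduction modulo $\varpi$. Let $\xi$ be a coordinate on $\cH$, and let $\epsilon=e+\xi h-\xi^2f$ be the universal nilpotent element of $\fs$.

\begin{proposition}\label{prop:cass}
Let $\Xi$ be an admissible locally analytic representation of $G$. Suppose that $\epsilon$ is bijective on $\Xi\ho\cO(Y)$ for all $Y$ in an affinoid covering of $\cH$. Then $\Xi=0$.
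\end{proposition}

\begin{proof}
Suppose $\Xi\ne0$. By duality, every element of $\Xi^*$ lies in $\epsilon(\Xi^*\ho\cO(Y))$.

\emph{A lattice.} Write the Lie algebra as $\fs\times\mathfrak k$. Let $\Lambda\subset\fs$ be the lattice spanned by $e,h,f$, and let $\Lambda'\subset\mathfrak k$ be a Lie lattice. For $n\geq1$, let $\mathsf U$ and $\mathsf R$ be the $\varpi$-adically completed enveloping algebras of $p^n(\Lambda\times\Lambda')$ and $p^n\Lambda'$. Their reductions are commutative polynomial rings.

The Banach distribution algebras $D_r$ of a uniform subgroup are finite over the closures $\mathsf U_r$ of the enveloping algebra. These closures are cofinal with the rings $\mathsf U[1/p]$ as $n$ varies \cite[Theorem 1.4.2]{Koh}. Put $M_r=D_r\otimes\Xi^*$. Choose in turn $r_0$ with $M_{r_0}\neq0$, then $n$ such that $p^n(\Lambda\times\Lambda')$ has norm $<1$ in $D_{r_0}$, and then $r\geq r_0$ such that $\mathsf U_r$ maps to $\mathsf U[1/p]$.

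Let $M$ be a finitely generated $\mathsf U$-lattice in $\mathsf U[1/p]\otimes_{\mathsf U_r}M_r$. The image of $\Xi^*$ is dense in $M[1/p]$. The map $M\to M_{r_0}$ is nonzero with bounded image. So $M\ne\mathfrak mM$, where $\mathfrak m$ is generated by $\varpi$ and $p^n(\Lambda\times\Lambda')$. In other words, the support $Z$ of $\bar M$ contains the origin. Let $Z'$ be the linear subspace where $p^n\Lambda$ vanishes.

\emph{Case 1: no irreducible component of $Z$ lies in $Z'$.} Extend scalars to the residue field of the Gauss point of $\cH$, and replace $\epsilon$ by $p^n\epsilon$. Then $\epsilon$ has dense image in $M[1/p]$. Let $\mathsf K$ and $\mathsf C$ be its kernel and cokernel on $\bar M$. We have $\mathsf C\ne0$, since $Z$ contains the origin. As $\bar\xi$ is transcendental, an associated prime of $\bar M$ that contains $\epsilon$ contains $p^n\Lambda$. So $\mathsf K$ is supported on $Z'$ and is finite over $\bar{\mathsf R}$.

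For $i\geq1$ let $\mathsf K_i\subset\mathsf K$ be the image of $\{m:\epsilon m\in\varpi^iM\}$. For $i\ge0$ let $\mathsf C_i\subset\mathsf C$ be the image of $\{m:\varpi^im\in\epsilon M\}$. The map $\varpi^{-i}\epsilon$ induces $\bar{\mathsf R}$-linear surjections
\[
\mathsf K_i/\mathsf K_{i+1}\to\mathsf C_i/\mathsf C_{i-1}.
\]
We have $\mathsf C_0=0$, and $\mathsf C=\bigcup_i\mathsf C_i$ by density. Hence $\operatorname{length}\mathsf C_\fq\le\operatorname{length}\mathsf K_\fq$ for every prime $\fq$ of $\bar{\mathsf R}$. In particular $\mathsf K\ne0$.

Take $\fq$ minimal in the support of $\mathsf K$, and let $\mathfrak Q$ be the corresponding point of $Z'$. Then
\[
\operatorname{length}\mathsf C_{\mathfrak Q}\le\operatorname{length}\mathsf K_{\mathfrak Q}<\infty .
\]
So $\bar M_{\mathfrak Q}$ has dimension at most $1$. The dimension is exactly $1$, because $\mathfrak Q$ is not a generic point of $Z$. But then $\operatorname{length}\mathsf C_{\mathfrak Q}-\operatorname{length}\mathsf K_{\mathfrak Q}$ is the multiplicity of $\bar M_{\mathfrak Q}$ with respect to $\epsilon$, which is positive. This is a contradiction.

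\emph{Case 2: some component of $Z$ lies in $Z'$.} Let $\mathfrak Q$ be its generic point and $\fq$ the corresponding prime of $\bar{\mathsf R}$. All commutators in $\mathsf U$ are divisible by $\varpi$, so every multiplicative subset of $\mathsf U/\varpi^i$ is an Ore set. Localizing modulo $\varpi^i$ and passing to the limit, we obtain a complete Noetherian ring $\mathsf R_\fq$ and a complete $\varpi$-torsion free module $\mathsf N$ with $\bar{\mathsf N}=\bar M_{\mathfrak Q}$.

This reduction is a nonzero quotient of $\bar M_\fq$ of finite length. So $\mathsf N$ is finite over $\mathsf R_\fq$ and is generated by the image of $M$. The algebra $\fs$ acts on the Banach space $\mathsf N[1/p]$ by bounded $\mathsf R_\fq$-linear operators.

The ring $\mathsf R_\fq\ho\cO(Y)$ is Noetherian. Hence the image of $\epsilon$ on $\mathsf N\ho\cO(Y)$ is a closed submodule. It contains the image of $\Xi^*$, so $\epsilon$ is surjective. A surjective endomorphism of a Noetherian module is bijective.

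On every disc of a fixed small radius, $\epsilon(\xi)$ is conjugate to its value at any one point by a convergent exponential of $f$. Near $\infty$ the same holds for $\xi^{-2}\epsilon$ and $e$. Every such disc meets $\cH$. So $\epsilon$ is bijective also on finitely many discs covering $\PP^1(L)$. For $m\in\mathsf N$, the form $\epsilon^{-1}m\,d\xi$ is then a global section of $\mathsf N\ho\Omega^1$ on $\PP^1$, and so it vanishes. This gives $\mathsf N=0$, a contradiction.
\end{proof}

\end{document}
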